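# Supersonic Patches and the von Neumann Paradox in Self-Similar Shock Reflection for Potential Flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** When a weak shock meets a wedge whose angle is below the detachment angle, neither a two-shock nor a three-shock configuration is available. In 1947, Guderley proposed that this paradox is resolved by a supersonic patch behind the triple point. We prove that such a patch is necessary for self-similar potential flow: for weak incident shocks and every wedge angle below the detachment angle, the disturbed flow of any Lipschitz weak solution is pseudo-supersonic on a set of positive measure. The admissible shock strengths are given by an explicit condition, which always holds when $\gamma\ge3$. The proof rests on a local theorem: a compressive triple point with pseudo-subsonic flow behind it is asymptotically a pure three-shock configuration. In particular, the reflected wave cannot degenerate to zero strength there, and the velocity cannot have a bounded singularity. We also show, for every shock strength, that no Mach reflection with pseudo-subsonic disturbed flow exists at or above the detachment angle. No regularity of the shocks is assumed.

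**Keywords.** Shock reflection · von Neumann paradox · Guderley reflection · triple point · transonic shock · free boundary · potential flow

## 1. Introduction

A plane shock that strikes a wedge is reflected in a self-similar pattern. Regular reflection, in which the incident and reflected shocks meet on the wall, requires the wedge angle to be at least the detachment angle $\theta^{\rm d}$. For smaller angles, experiments show an incident shock, a reflected wave, and a Mach stem meeting at a triple point. Yet for weak shocks the Rankine–Hugoniot conditions do not permit three shocks to meet in this way. This conflict goes back to von Neumann [23] and is known as the von Neumann paradox [2].

Three resolutions have been proposed within inviscid theory.

- **(a)** The flow behind the triple point is subsonic but singular; see Tabak–Rosales [25].
- **(b)** The flow is subsonic, and the reflected wave has zero strength at the triple point. A pattern of this kind was suggested by Colella–Henderson [12], and a related one was studied for the nonlinear wave system in [4].
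- **(c)** There is a supersonic patch behind the triple point, as proposed by Guderley [17].

Highly resolved computations [19, 20, 26, 27] and experiments [24] support (c). The patch is so small that it went undetected for about fifty years.

The rigorous global theory for potential flow concerns the other side of the transition. Chen–Feldman [5, 7] constructed regular reflections, and Chen–Feldman–Xiang proved the convexity of their transonic shocks [8] and obtained uniqueness [9]. Elling [14] excluded strong regular reflections in a natural class. These results concern solutions of a prescribed shape. For irregular reflection, there are Morawetz's asymptotic analysis [22], the restrictions on (a) obtained by Gamba–Rosales–Tabak [16] for the transonic small disturbance equations, and local stability theorems for given Mach configurations of the Euler equations [10, 11]. To our knowledge, the necessity of a supersonic patch has not been proved before.

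In this paper, we exclude both (a), for bounded velocities, and (b) for the potential flow equation. It follows that every Lipschitz weak solution has a supersonic patch in the regime of the paradox (Theorem 2.2). We also prove that solutions without such patches cannot form a Mach stem when regular reflection is possible (Theorem 2.3). Thus, for this class of solutions, von Neumann's detachment criterion follows without any assumption on the shape of the reflection.

There are two main observations. The first concerns (b). Let $x$ measure the distance inside the sonic circle, and $y$ the distance behind the incident shock. The linearized equation, of the kind studied by Lighthill [21], has the solutions $\mu yx^{3/2}$ to leading order, and these are consistent with (b). However, they have exactly the homogeneity of the nonlinear equation. For a compressive wave, the nonlinear term raises the amplitude from $\mu$ to $\mu+c\mu^2$ on passing to a smaller scale. The amplitude therefore blows up at the triple point, however small it is initially, and the reflected wave overtakes the sonic circle. This resembles blow-up at the critical Fujita exponent [18].

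The second observation concerns (a). After a blow-up at the triple point, one linear combination of the potential and the stream function vanishes on both the reflected shock and the Mach stem. The two free boundary conditions then become a single Dirichlet condition on a quadrant. We prove a Liouville theorem for this problem that allows the ellipticity to degenerate.

Our results are necessary conditions on solutions. We do not construct a solution below the detachment angle, and we do not establish the sequence of patches observed in [26]. The full Euler system is not treated.

The paper is arranged as follows. In §2, we formulate the problem and state the theorems. In §3, we derive pointwise inequalities for weak solutions. Degenerate triple points are excluded in §4, and singular ones in §5. In §6, we apply these results to the wedge problem.

On terminology: we omit the prefix "pseudo" from now on, and the word *subsonic* always includes the sonic case.

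## 2. The Potential Flow Equation and the Shock Reflection Problem

### 2.1. The potential flow equation

Fix $\gamma>1$ and $\rho_0>0$. In the self-similar variable $\xi\in\mathbb R^2$, the potential $\varphi$ satisfies
$$\mathcal N\varphi:=\operatorname{div}\mathcal A(D\varphi,\varphi)+2\rho(D\varphi,\varphi)=0,\tag{2.1}$$
where
$$\mathcal A(z,s)=\rho(z,s)z,\qquad \rho^{\gamma-1}(z,s)=c^2(z,s)=\rho_0^{\gamma-1}-(\gamma-1)\big(s+\tfrac12|z|^2\big).$$
For $\psi\in C^2$,
$$\mathcal N\psi=\frac{\rho}{c^2}\,(c^2I-D\psi\otimes D\psi):(D^2\psi+I).\tag{2.2}$$
The inequality $|z|\le c(z,s)$ is equivalent to $|z|\le c_*(s)$, where
$$c_*^2(s)=\tfrac{2}{\gamma+1}\big(\rho_0^{\gamma-1}-(\gamma-1)s\big).$$
We say that $\varphi$ is *subsonic* in a set if $|D\varphi|\le c_*(\varphi)$ almost everywhere in it. The mass flux $m(q,s)=q\rho$, with $q=|z|$, satisfies
$$m_q=\rho\Big(1-\frac{q^2}{c^2}\Big)=\frac{(\gamma+1)\rho}{2c^2}\,(c_*^2-q^2).\tag{2.3}$$
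A *uniform state* with velocity $\mathbf v$ is a function $-\frac12|\xi|^2+\mathbf v\cdot\xi+{\rm const}$. Its density is constant.

### 2.2. Weak solutions and the Rankine–Hugoniot conditions

The incident shock separates the uniform states
$$\varphi_0=-\tfrac12|\xi|^2,\qquad \varphi_1=-\tfrac12|\xi|^2+u_1(\xi_1-w_0),$$
with velocities $\mathbf v_0=0$ and $\mathbf v_1=(u_1,0)$, densities $\rho_0<\rho_1$, and sound speeds $c_0,c_1$. With $w_1=w_0-u_1$, we have
$$\rho_0w_0=\rho_1w_1,\qquad w_0>c_0,\qquad 0<w_1<c_1.$$
Set $\bar\varphi=\min(\varphi_0,\varphi_1)$. Let $\mathcal B=\{|\xi-\mathbf v_1|<c_1\}$ be the sonic disc of state (1).

For a wedge angle $\theta_{\rm w}\in(0,\frac\pi2)$, the flow occupies the convex sector
$$\Lambda=\{\xi_2>0,\ \xi\cdot\nu_{\rm w}>0\},\qquad \nu_{\rm w}=(-\sin\theta_{\rm w},\cos\theta_{\rm w}),$$
with vertex $O$. We write $\nu$ for the inner normal to $\partial\Lambda$. At $O$, a condition involving $\nu$ is imposed for both normals. Put
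$$P(\theta)=w_0(1,\tan\theta),\qquad P_0=P(\theta_{\rm w}),\qquad S_0=\overline\Lambda\cap\{\xi_1=w_0\}.$$

**Definition 2.1.** A locally Lipschitz function $\varphi$ on $\overline\Lambda$ is a *weak solution* if its density has a positive lower bound, $\varphi=\bar\varphi$ outside a bounded set, and
$$\int_\Lambda\big(\mathcal A(D\varphi,\varphi)\cdot D\zeta-2\rho(D\varphi,\varphi)\zeta\big)\,d\xi=0\qquad\text{for all }\zeta\in C_c^\infty(\mathbb R^2).$$
The *disturbed region* is $\Omega=\{\xi\in\overline\Lambda:\varphi\ne\bar\varphi\}$.

The integral identity contains the Rankine–Hugoniot conditions and the slip condition. We do not need an entropy condition. Throughout,
$$b_i=\varphi_i-\varphi,\qquad b=\bar\varphi-\varphi=\min(b_0,b_1).$$
At a given point $\xi$, we write $z_i=D\varphi_i(\xi)=\mathbf v_i-\xi$ and
$$H_i(z)=\big(\mathcal A(z,\varphi_i(\xi))-\rho_iz_i\big)\cdot(z-z_i).$$
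The equation $H_i(z)=0$ says that $z$ is joined to state $(i)$ by a jump satisfying the Rankine–Hugoniot conditions.

At $P(\theta)$, let $\mathbf t=-(\cos\theta,\sin\theta)$ and $\mathbf n=(-\sin\theta,\cos\theta)$. Then $z_0=q_0\mathbf t$ and $z_1=U\mathbf t-V\mathbf n$, where
$$q_0=\frac{w_0}{\cos\theta},\qquad U=q_0-u_1\cos\theta>0,\qquad V=u_1\sin\theta .$$
Consequently,
$$H_1(q\mathbf t)=\rho_1V^2-(U-q)\big(m(q)-\rho_1U\big).\tag{2.4}$$
A *state (2)* for the angle $\theta$ is a uniform state $\varphi_2$ with $\varphi_2=\bar\varphi$ and $D\varphi_2=q_2\mathbf t$ at $P(\theta)$, where $q_2\in(0,U)$ is a zero of (2.4). The *detachment angle* $\theta^{\rm d}\in(0,\frac\pi2)$ is the smallest angle for which a state (2) exists. Such a state exists for every $\theta\in[\theta^{\rm d},\frac\pi2)$; see [7, Chapter 7].

### 2.3. Main theorems

**Definition 2.2.** A point $T\in S_0\setminus\{P_0\}$ is a *triple point* if $T\in\overline\Omega$, while the points of $S_0$ above $T$ and sufficiently close to it are not in $\overline\Omega$. It is *compressive* if $\varphi\le\bar\varphi$ near $T$.

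Thus a triple point is simply a point where the undisturbed incident shock ends. The inequality $\varphi\le\bar\varphi$ holds behind compressive shocks that run into states (0) and (1).

Define $\theta^{\rm t}\in(0,\frac\pi2]$ by
$$\sin^2\theta^{\rm t}=\min\Big\{1,\ \frac{c_1^2-w_1^2}{w_0^2-w_1^2}\Big\}.\tag{2.5}$$

**Theorem 2.1.** *Let $T=P(\theta_T)$ be a compressive triple point of a weak solution $\varphi$. Assume that $\varphi$ is subsonic in $\Omega$ near $T$. Then:*

(i) *$T\notin\overline{\mathcal B}$.*

(ii) *There is a vector $z_2$ with $|z_2|\le c_*(\varphi(T))$ and $H_0(z_2)=H_1(z_2)=0$ at $T$ such that*
$$\varphi(\xi)=\varphi(T)+\min_{i=0,1,2}z_i\cdot(\xi-T)+o(|\xi-T|).$$

(iii) *$\theta_T>\theta^{\rm t}$.*

*In particular, if a compressive triple point satisfies $\theta_T\le\theta^{\rm t}$, then each of its neighborhoods contains a subset of $\Omega$ of positive measure on which $|D\varphi|>c$.*

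The proof uses the equation only near $T$. In the next theorem, nothing is assumed about the solution beyond Definition 2.1.

**Theorem 2.2.** *Assume that the incident shock satisfies*
$$\theta^{\rm d}\le\theta^{\rm t}.\tag{2.6}$$
*Then, for every $\theta_{\rm w}\in(0,\theta^{\rm d})$ and every weak solution $\varphi$, the set*
$$\{\xi\in\Omega:\ |D\varphi|>c(D\varphi,\varphi)\}$$
*has positive measure. For an arbitrary incident shock, the same conclusion holds for all sufficiently small $\theta_{\rm w}>0$.*

**Theorem 2.3.** *Let the incident shock be arbitrary, let $\theta_{\rm w}\in[\theta^{\rm d},\frac\pi2)$, and let $\varphi_2$ be a state (2) for $\theta_{\rm w}$. Let $\varphi$ be a weak solution that is subsonic on the set where it differs from both $\bar\varphi$ and $\min(\bar\varphi,\varphi_2)$. Then*
$$\min(\bar\varphi,\varphi_2)\le\varphi\le\bar\varphi\qquad\text{in }\Lambda.$$
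*In particular, $\varphi=\varphi_0$ in $\{\xi_1\ge w_0\}$, and there is no triple point.*

**Remark 2.1.** Condition (2.6) holds for all incident shocks if $\gamma\ge3$, and for all sufficiently weak ones if $1<\gamma<3$. Indeed, with $R=\rho_1/\rho_0$, the Bernoulli law gives
$$\frac{w_0^2-c_1^2}{w_0^2-w_1^2}=\frac1{1-R^{-2}}-\frac{\gamma-1}{2(1-R^{1-\gamma})}.$$
For $\gamma\ge3$ this is nonpositive, so $\theta^{\rm t}=\frac\pi2$. For $\gamma<3$ it equals $\cos^2\theta^{\rm t}$ and tends to $\frac{3-\gamma}4<\frac12$ as $R\to1$. Also, for $\theta=\frac\pi4$ we have $U\to\sqrt2c_0$ and $V\to0$, so (2.4) is negative for some $q\in(0,U)$. Hence $\theta^{\rm d}\le\frac\pi4<\theta^{\rm t}$ for weak shocks.

The condition is not restricted to nearly acoustic shocks. For $\gamma=1.4$ and $R=1.5$, one finds $\theta^{\rm t}>47^\circ$, while (2.4) is negative at $\theta=46.5^\circ$, $q=1.1c_0$.

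**Remark 2.2.** Alternative (ii) of Theorem 2.1 cannot be dismissed altogether: Elling [15] found that potential flow admits pure triple shocks when $\gamma<3$. This is the reason for (2.6). The wedge geometry matters in Theorem 2.3, since the detachment criterion can fail for other geometries [13].

## 3. Basic Properties of Solutions

We show that subsonic weak solutions satisfy pointwise inequalities at contact points with smooth functions. This follows the viscosity approach to free boundary problems [3]. For classical solutions, a comparison principle for (2.1) is given in [6].

### 3.1. A monotone extension of the flux

If $z,z'$ have lengths $q,q'$ and make the angle $\vartheta$, then
$$\Big(m\frac zq-m'\frac{z'}{q'}\Big)\cdot(z-z')=(m-m')(q-q')+(mq'+m'q)(1-\cos\vartheta)\tag{3.1}$$
for any numbers $m,m'$.

**Lemma 3.1.** *Fix $s$ with $c_*(s)>0$, and write $A=\mathcal A(\cdot,s)$. There is $\delta>0$ such that, for $|z|,|z'|\le c_*$,*
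$$(A(z)-A(z'))\cdot(z-z')\ge\delta\big(|z-z'|^3+|A(z)-A(z')|^2\big).$$

*Proof.* By (2.3), $m_q$ is comparable to $c_*-q$ on $[0,c_*]$. Hence the first term in (3.1) controls $|q-q'|^3$ and $(m-m')^2$. The second is comparable to $qq'(1-\cos\vartheta)$. Now use $|z-z'|^2=(q-q')^2+2qq'(1-\cos\vartheta)$ and the same formula for $|A(z)-A(z')|^2$. ∎

For $\omega\ge0$, define
$$\tilde m(q,s)=m(\min(q,c_*),s)+\omega(q-c_*)_+^2,\qquad \tilde\rho=\tilde m/q,\qquad \tilde{\mathcal A}=\tilde\rho z .$$
These functions are $C^1$ by (2.3), and they agree with $m,\rho,\mathcal A$ for $q\le c_*$. Moreover, $\tilde\rho\ge\rho$ wherever $\rho$ is defined. For $\omega>0$, the map $\tilde{\mathcal A}$ is strictly monotone in $z$, and $D_z\tilde{\mathcal A}$ is positive definite unless $|z|=c_*$.

Let $\tilde{\mathcal N}$ be the operator (2.1) formed with $\tilde{\mathcal A}$ and $\tilde\rho$. We also set
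$$\tilde H_i(z)=\big(\tilde{\mathcal A}(z,\varphi_i(\xi))-\rho_iz_i\big)\cdot(z-z_i).$$
We take $\omega>0$ in the proofs of this section, and $\omega=0$ everywhere else.

Let $\varphi$ be a weak solution, $\psi\in C^2$, and $\zeta$ a Lipschitz function with small support. Write $\mathcal A,\rho$ for the values on $\varphi$, and $\tilde{\mathcal A}_\psi,\tilde\rho_\psi$ for those on $\psi$. Then
$$\int_\Lambda\big((\mathcal A-\tilde{\mathcal A}_\psi)\cdot D\zeta-2(\rho-\tilde\rho_\psi)\zeta\big)=\int_\Lambda\zeta\,\tilde{\mathcal N}\psi+\int_{\partial\Lambda}\zeta\,\tilde{\mathcal A}_\psi\cdot\nu.\tag{3.2}$$

### 3.2. Inequalities at contact points

Let $\xi_0\in\overline\Lambda$, and let $\psi\in C^2$ satisfy $\psi(\xi_0)=\varphi(\xi_0)$. We say that $\psi$ *touches $\varphi$ from above* at $\xi_0$ if $\varphi\le\psi$ near $\xi_0$ and, in case $\xi_0\in\partial\Lambda$, also $D\psi(\xi_0)\cdot\nu<0$. Touching *from below* is defined by reversing both inequalities.

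**Lemma 3.2.** *Let $\varphi$ be subsonic near $\xi_0$. If $\psi$ touches $\varphi$ from above (resp. below) at $\xi_0$, then $|D\psi|\le c_*(\psi)$ and $\mathcal N\psi\ge0$ (resp. $\mathcal N\psi\le0$) at $\xi_0$.*

*Proof.* We treat touching from above; the other case is symmetric. The direction $-D\psi(\xi_0)$ points into $\Lambda$, and $\varphi$ has Lipschitz constant $c_*(\varphi(\xi_0))+o(1)$ near $\xi_0$. Comparing $\varphi$ and $\psi$ in this direction gives $|D\psi(\xi_0)|\le c_*$.

Suppose that $\mathcal N\psi(\xi_0)=\tilde{\mathcal N}\psi(\xi_0)=-2\delta<0$. Near $\xi_0$, set
$$\psi_\varepsilon=\psi+|\xi-\xi_0|^4-\varepsilon,\qquad\zeta=(\varphi-\psi_\varepsilon)_+ .$$
Then $0\le\zeta\le\varepsilon$, $\zeta\not\equiv0$, and the support of $\zeta$ shrinks to $\xi_0$ as $\varepsilon\to0$. The right side of (3.2) for $\psi_\varepsilon$ is at most $-\delta\int\zeta$.

Since $\varphi=\psi_\varepsilon+\zeta$ on $\{\zeta>0\}$, the integrand on the left is at least
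$$M-C\zeta(|D\zeta|+\zeta),\qquad M=\big(\tilde{\mathcal A}(D\varphi,\varphi)-\tilde{\mathcal A}(D\psi_\varepsilon,\varphi)\big)\cdot D\zeta\ge0.\tag{3.3}$$
By strict monotonicity and compactness, for each $\delta'>0$ there is $C'$ such that $|D\zeta|\le\delta'+C'M$. For small $\varepsilon$, the left side is therefore at least $-C(\delta'+\varepsilon)\int\zeta$. This is a contradiction when $\delta'$ is small. ∎

In the next two lemmas, we assume that $\varphi(\xi_0)=\bar\varphi(\xi_0)$, and that near $\xi_0$ we have $\varphi\le\bar\varphi$ and $\varphi$ is subsonic in $\Omega$.

**Lemma 3.3.** *Let $\xi_0\in\{\xi_1<w_0\}$. If $\psi$ touches $\varphi$ from above at $\xi_0$, then $\tilde H_1(D\psi)\le0$ at $\xi_0$.*

*Proof.* Suppose that $\tilde H_1(D\psi)>0$. This remains true for a small $\omega>0$. The function $d=\varphi_1-\psi$ has $Dd(\xi_0)\ne0$. For $\delta\in(0,1)$ and $N>0$, put
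$$\hat\psi=\psi+\delta d-Nd^2.$$
Near $\xi_0$, we have $\hat\psi\ge\psi$ where $d\ge0$, and $\hat\psi\ge\varphi_1$ where $d<0$. Thus $\hat\psi\ge\varphi$.

Fix $\delta$ small so that, at $\xi_0$, the strict inequalities for $D\psi$ hold also for $D\hat\psi$, and $|D\hat\psi|\ne c_*$. Then $\tilde{\mathcal N}\hat\psi(\xi_0)\to-\infty$ as $N\to\infty$, whereas $D\hat\psi(\xi_0)$ does not depend on $N$.

Repeat the preceding proof with $\hat\psi$. In $\Omega$, (3.3) is at least $-C\zeta$. Outside $\Omega$, we have $D\varphi=D\varphi_1$ a.e., so the first term of the integrand in (3.2) is close to $\tilde H_1(D\hat\psi)>0$ on $\{\zeta>0\}$. Hence the left side of (3.2) is at least $-C\int\zeta$ for small $\varepsilon$, with $C$ independent of $N$. A large $N$ gives a contradiction. ∎

**Lemma 3.4.** *Let $\xi_0\in\overline\Omega$ lie outside the closed segment $\overline{OP_0}$. Assume that $\psi\in C^2$, $\psi(\xi_0)=\varphi(\xi_0)$, and $\psi\le\varphi$ in $\Omega$ near $\xi_0$. If $\xi_0\in\partial\Lambda$, assume also that $D\psi(\xi_0)\cdot\nu>0$. Then $\tilde H_i(D\psi)\ge0$ at $\xi_0$ for some $i$ with $\varphi_i(\xi_0)=\bar\varphi(\xi_0)$.*

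*Proof.* Suppose that $\tilde H_i(D\psi)<0$ for each such $i$. Choose one of them, and put $d=\varphi_i-\psi$. Then $d\ge0$ in $\Omega$ near $\xi_0$. Define
$$\psi_\varepsilon=\psi-\delta d+Nd^2-|\xi-\xi_0|^4+\varepsilon,$$
with $\omega$ and $\delta$ chosen as in the preceding proof. Then $\tilde{\mathcal N}\psi_0(\xi_0)\to+\infty$ as $N\to\infty$. Let
$$\zeta_1=(\psi_\varepsilon-\varphi)_+,\qquad\zeta_2=(\psi_\varepsilon-\bar\varphi)_+,\qquad\zeta=\zeta_1-\zeta_2\ge0.$$
Multiply these functions by a fixed cutoff equal to one near $\xi_0$. For small $\varepsilon$, this does not change them on $\overline\Omega$ near $\xi_0$, where $\zeta_2\le\zeta_1\le\varepsilon$. The function $\zeta$ vanishes outside $\Omega$, and $\int\zeta>0$ because $\xi_0\in\overline\Omega$.

Since $\xi_0\notin\overline{OP_0}$, the function $\bar\varphi$ satisfies the weak formulation near $\xi_0$. Denoting its flux and density by $\bar{\mathcal A},\bar\rho$, we obtain
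$$\int_\Omega\big((\mathcal A-\bar{\mathcal A})\cdot D\zeta_2-2(\rho-\bar\rho)\zeta_2\big)=0.$$
Adding this to (3.2) gives
$$\int_\Omega\zeta\,\tilde{\mathcal N}\psi_\varepsilon\le\int_\Omega\Big((\mathcal A-\tilde{\mathcal A}_{\psi_\varepsilon})\cdot D\zeta_1+(\tilde{\mathcal A}_{\psi_\varepsilon}-\bar{\mathcal A})\cdot D\zeta_2+C\zeta_1\Big).$$
By monotonicity, the first term on the right is at most $C\zeta_1=C\zeta+C\zeta_2$. On $\{\zeta_2>0\}$, the second is bounded above by a negative constant, so it absorbs $C\zeta_2$ when $\varepsilon$ is small. Hence $\int\zeta\,\tilde{\mathcal N}\psi_\varepsilon\le C\int\zeta$ with $C$ independent of $N$, a contradiction. ∎

## 4. Proof of Theorem 2.1(i): The Reflected Wave Cannot Degenerate

Throughout this section, we suppose that $T\in\overline{\mathcal B}$ and seek a contradiction. There are four steps:

1. The solution is disturbed throughout the part of $\mathcal B$ behind $S_0$ near $T$, and hence $T\in\partial\mathcal B$.
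2. We construct a family of strict subsolutions at the critical scale.
3. These force the amplitude of the disturbance to blow up at $T$.
4. A disturbance of large amplitude reaches $S_0$ above $T$.

We use Lemma 3.2 in the following form. Suppose that $b-\beta$ has a local minimum at a point of $\{\xi_1<w_0\}$ near which $\varphi$ is subsonic. Then, at that point,
$$\mathcal L\beta:=(c^2I-z\otimes z):D^2\beta\le0,\qquad z=D\varphi_1-D\beta,\quad c=c(z,\varphi_1-b).\tag{4.1}$$
Note that $0\le b\le\beta$ at a nonpositive minimum of $b-\beta$.

### 4.1. Step 1: Positivity inside the sonic disc

**Lemma 4.1.** *For small $R$, $b>0$ in the convex set $D_R=\mathcal B\cap\{\xi_1<w_0\}\cap B_R(T)$.*

*Proof.* **1.** Since state (1) is subsonic in $\mathcal B$, $\varphi$ is subsonic in $D_R$. Suppose that $b$ vanishes somewhere in $D_R$ but not identically. Then there is a ball $B_r(\xi')\Subset D_R$ in which $b>0$ and whose boundary contains a zero of $b$. Let
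$$\beta=\varepsilon\big(e^{-N|\xi-\xi'|^2}-e^{-Nr^2}\big).$$
For $N$ large and then $\varepsilon$ small, $\mathcal L\beta>0$ on the closed annulus $r/2\le|\xi-\xi'|\le r$ wherever $0\le b\le\beta$, and $b\ge\beta$ on its inner boundary. By (4.1), $b\ge\beta$ in the annulus. Then $b-\beta$ has a local minimum at the zero of $b$, contrary to (4.1).

**2.** It remains to show that $b\not\equiv0$ in $D_R$. Where $\bar\varphi=\varphi_i$ and $|z_i|\ge c_i$, the subsonic condition in $\Omega$ gives
$$|z_i-Db|^2\le c_*^2(\varphi_i-b)\le|z_i|^2+Cb.$$
Therefore $z_i\cdot Db\ge-Cb$ a.e. in that region near $T$. By Gronwall's inequality and continuity, the positivity of $b$ propagates along segments directed toward $\mathbf v_i$ in that region.

Take a point of $\Omega$ close to $T$. If necessary, move it toward $\mathbf v_0$ until it crosses $S_0$, and then toward $\mathbf v_1$ until it enters $\mathcal B$. This produces a point of $D_R$ where $b>0$. ∎

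If $T\in\mathcal B$, Lemma 4.1 shows that the points of $S_0$ just above $T$ belong to $\overline\Omega$. This contradicts Definition 2.2. Hence $T\in\partial\mathcal B$.

### 4.2. Step 2: Subsolutions at the critical scale

Translate and rescale so that $\mathbf v_1=0$ and $c_1=\rho_1=1$. Then $T=(w,k)$ with $w,k>0$ and $w^2+k^2=1$. Near $T$, we use the coordinates
$$x=1-|\xi|^2,\qquad y=w-\xi_1 .$$
The sonic disc is $\{x>0\}$, and the part of $S_0$ above $T$ is $\{y=0,\ x<0\}$. With $\mathbf e_1=(1,0)$,
$$D\beta=-2\beta_x\xi-\beta_y\mathbf e_1,$$
$$D^2\beta=4\beta_{xx}\,\xi\otimes\xi+2\beta_{xy}(\xi\otimes\mathbf e_1+\mathbf e_1\otimes\xi)+\beta_{yy}\,\mathbf e_1\otimes\mathbf e_1-2\beta_xI .$$
Put $p=-\xi\cdot D\beta=2(1-x)\beta_x+\xi_1\beta_y$. In (4.1),
$$z=-\xi-D\beta,\qquad c^2=1+(\gamma-1)\big(b+p-\tfrac12|D\beta|^2\big).$$
Let $\varrho=b+|\beta_x|+|\beta_y|$. For $\varrho\le1$, the matrix $a=c^2I-z\otimes z$ satisfies
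$$a[\xi,\xi]=(1-x)\big(x+(\gamma+1)p\big)+O(b+|D\beta|^2),$$
$$a[\xi,\mathbf e_1]=x\xi_1+O(\varrho),\qquad a[\mathbf e_1,\mathbf e_1]=1-\xi_1^2+O(\varrho),\qquad \operatorname{tr}a=1+x+O(\varrho).$$
It follows that
$$\mathcal L\beta=4\big(x+2(\gamma+1)\beta_x\big)\beta_{xx}-2\beta_x+k^2\beta_{yy}+\mathcal E,\tag{4.2}$$
where
$$|\mathcal E|\le C\Big((x^2+\beta_x^2+|\beta_y|+b)|\beta_{xx}|+(|x|+\varrho)(|\beta_{xy}|+|\beta_x|)+(|y|+\varrho)|\beta_{yy}|\Big).\tag{4.3}$$

For small $r>0$, let $X=x/r^2$ and $Y=y/r$. Define
$$Z=Y(1+X-X^2+Y-Y^2),\qquad\mathcal D=\{X>0,\ Y>0,\ Z>0\}.$$
Then $\mathcal D\subset(0,2)^2$, and $Z\ge Y$ on $[0,1]^2$. For $\mu\ge0$ and $\delta>0$, set
$$\Gamma=\mu Y+\delta Z,\qquad\beta=r^4X^{3/2}\,\Gamma.\tag{4.4}$$

**Lemma 4.2.** *There is $\delta_0\in(0,1)$ and, for each $\mu_1\ge0$, a constant $C_1$ with the following property. If $\mu\le\mu_1$, $\delta\le\delta_0$, and $C_1r(\mu+\delta)\le\delta$, then*
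$$r^{-2}\mathcal L\beta\ge\Gamma^2+\delta X^{3/2}(k^2-28XY)$$
*at each point of $\mathcal D$ where $0\le b\le\beta$.*

*Proof.* The linear part of (4.2), divided by $r^2$, equals
$$X^{3/2}\big(4X\Gamma_{XX}+10\Gamma_X+k^2\Gamma_{YY}\big)=\delta X^{3/2}\big(2k^2+(10-6k^2)Y-28XY\big).$$
The quadratic term, divided by $r^2$, equals
$$8(\gamma+1)\big(\tfrac32\Gamma+X\Gamma_X\big)\big(\tfrac34\Gamma+3X\Gamma_X+X^2\Gamma_{XX}\big)\ge2\Gamma^2-C\delta^2X^2,$$
because $\Gamma_X$ and $\Gamma_{XX}$ are $O(\delta)$.

To estimate $\mathcal E$, let $\bar\mu=\mu+\delta$ and $W=\Gamma+\bar\mu X\le C\bar\mu$. We have
$$\varrho\le Cr^2X^{1/2}W,\qquad|\beta_{xx}|\le CX^{-1/2}W,\qquad|\beta_{xy}|\le Cr\bar\mu X^{1/2},$$
$$r^{-4}b+r^{-3}|\beta_y|+r^{-2}|\beta_{yy}|\le C\bar\mu X^{3/2}.$$
Substitution into (4.3) gives
$$|\mathcal E|\le C(\mu_1)r^3\big(W^2+\bar\mu X^{3/2}\big)\le C'(\mu_1)r^3\big(\Gamma^2+\bar\mu X^{3/2}\big).$$
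The assertion follows by taking $\delta_0$ small and $C_1$ large. ∎

### 4.3. Step 3: Blow-up of the amplitude

**Lemma 4.3.** *As $(x,y)\to(0,0)$ with $x,y>0$, we have $b/(yx^{3/2})\to\infty$.*

*Proof.* Let $\mu_*$ be the lower limit of this quotient.

**1.** We show that $\mu_*>0$. Take $\mu=\mu_1=0$ in (4.4), and fix a small $r\le1/C_1$. By Lemma 4.2, $b-\beta$ has no negative minimum in $\mathcal D\cap\{28XY\le k^2\}$. By Lemma 4.1, $b$ has a positive lower bound on the compact set $\overline{\mathcal D}\cap\{28XY\ge k^2\}$. Hence $b>\beta$ on this set if $\delta$ is small. Since $\beta=0$ on $\partial\mathcal D$, we conclude that $b\ge\beta$ in $\mathcal D$. Thus $\mu_*\ge\delta$.

**2.** Suppose that $\mu_*<\infty$. Choose $\delta\le\min(\delta_0,\mu_*)$ such that
$$400\,\delta<(\mu_*k^2/112)^2,$$
and put $\mu=\mu_*-\delta/2$. For small $r$, Lemma 4.2 applies and $b\ge\mu yx^{3/2}$ in $\mathcal D$. In particular, $b\ge\beta$ on $\partial\mathcal D$.

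The lower bound in Lemma 4.2 is positive where $28XY\le k^2$. Elsewhere in $\mathcal D$, we have $Y>k^2/56$. Then $\Gamma\ge\mu_*k^2/112$, and the lower bound is at least $\Gamma^2-400\delta>0$. Hence $b\ge\beta$ in $\mathcal D$, by (4.1). Near $T$, this gives $b\ge(\mu+\delta)yx^{3/2}$. Therefore $\mu_*\ge\mu_*+\delta/2$, which is impossible. ∎

**Remark 4.1.** For small amplitudes, the gain in this proof is of order $\mu^2$ per step. This suggests that a disturbance of amplitude $\mu$ becomes strongly nonlinear only at distances of order $e^{-C/\mu}$ from $T$, which would account for the small size of the computed patches. We neither prove nor use this estimate.

### 4.4. Step 4: The disturbance reaches the incident shock above $T$

Consider the function
$$B(X,Y)=Y(e^{2X}-1)+Y^2-Y^4-\varepsilon(X-1)^2$$
on the set $\mathcal K=\{X\le3,\ Y\ge0,\ B\ge0\}$. The only point of $\mathcal K$ with $Y=0$ is $(1,0)$. At all other points, $e^{2X}\ge1-Y+Y^3>\frac12$. Hence $\mathcal K$ is compact, and bounded independently of $\varepsilon$.

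Fix $\varepsilon>0$ so small that, on $\mathcal K$,
$$8(\gamma+1)B_XB_{XX}+k^2B_{YY}=64(\gamma+1)Y^2e^{4X}+k^2(2-12Y^2)+O(\varepsilon)\ge k^2.\tag{4.5}$$
If $B_X\le0$ at a point of $\mathcal K$, then $X\ge1$ and $Y\le2\varepsilon$, so that $B_Y>0$ for small $\varepsilon$. Consequently,
$$\min_{\mathcal K}\big(k^2B_Y^2+4(\gamma+1)(B_X)_+^3\big)>0.\tag{4.6}$$

We now use a different scaling:
$$x=Kr^2(X-2),\qquad y=rY,\qquad\beta=K^3r^4B(X,Y).$$
Here $K$ is chosen large first, and then $r$ small. Constants in $O(\cdot)$ are independent of $K$, while those in $O_K(\cdot)$ may depend on it.

We claim that $b\ge\beta$ on $\mathcal K$. On $\{X=3\}$, this follows from $B\le e^6Y$ and Lemma 4.3. If the claim fails, $b-\beta$ therefore attains a negative minimum at an interior point of $\mathcal K$. There are two cases.

*Case 1: $b>0$ at this point.* By (4.2) and (4.3),
$$\mathcal L\beta=K^3r^2\big(8(\gamma+1)B_XB_{XX}+k^2B_{YY}+O(K^{-1})+O_K(r)\big).$$
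This is positive by (4.5), contrary to (4.1).

*Case 2: $b=0$ at this point.* Lemma 3.3 gives $\tilde H_1(z)\le0$ for $z=-\xi-D\beta$. Let $q=|z|$ and $q_1=|\xi|$, and let $\vartheta$ be the angle between $z$ and $z_1=-\xi$. Then $q_1$ and $c_*$ are both $1+O(Kr^2)$, and
$$q-q_1=-2K^2r^2B_X+O_K(r^3),\qquad\vartheta=kK^3r^3|B_Y|+O_K(r^4).$$
By (2.3),
$$\tilde m(q)-m(q_1)=-2(\gamma+1)K^4r^4\big((B_X)_+^2+O(K^{-1})+O_K(r)\big).$$
Thus (3.1) yields
$$\tilde H_1(z)=K^6r^6\big(4(\gamma+1)(B_X)_+^3+k^2B_Y^2+O(K^{-1})+O_K(r)\big).$$
This is positive by (4.6), again a contradiction.

The claim is proved. Since $B(1,Y)>0$ for small $Y>0$, the point $(x,y)=(-Kr^2,0)$ belongs to $\overline\Omega$ for every small $r$. These points lie on $S_0$ above $T$, contrary to Definition 2.2. This proves Theorem 2.1(i). ∎

## 5. Proof of Theorem 2.1(ii)–(iii): The Triple Point Cannot Be Singular

We now know that $T=(w_0,\tau)\notin\overline{\mathcal B}$. In this section, $z_i=(-w_i,-\tau)$, $c_*$, and $A=\mathcal A(\cdot,\varphi(T))$ are evaluated at $T$. Thus $|z_0|>|z_1|>c_*$.

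Let $z^\perp$ denote the counterclockwise rotation of $z$ through $\frac\pi2$, and define
$$F(z)=A(z)+\kappa z^\perp,\qquad\kappa=\rho_1\tau/w_0=\rho_1\tan\theta_T .$$
The relation $\rho_0w_0=\rho_1w_1$ gives
$$F(z_0)=F(z_1)=:F_* .\tag{5.1}$$
For every $\alpha\in\mathbb R$, the map $z\mapsto A(z)+\alpha z^\perp$ commutes with rotations, and its modulus $(m^2+\alpha^2q^2)^{1/2}$ is strictly increasing on $[0,c_*]$. Hence it maps the disc $\{|z|\le c_*\}$ bijectively onto a disc.

### 5.1. Blow-up limits

For a function $\phi$ of $x\in\mathbb R^2$, we now write $b_i=z_i\cdot x-\phi$ and $b=\min(b_0,b_1)$. For $C_0>0$, let $\mathcal S(C_0)$ be the class of Lipschitz pairs $(\phi,\eta)$ on $\mathbb R^2$ such that
$$b\ge0,\qquad|\eta|\le C_0b,\tag{5.2}$$
$$|D\phi|\le c_*,\qquad D\eta=\big(F(D\phi)-F_*\big)^\perp\qquad\text{a.e. in }\{b>0\}.\tag{5.3}$$
These pairs are uniformly Lipschitz, and (5.3) implies that $\operatorname{div}A(D\phi)=0$ in $\{b>0\}$.

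We use the following standard consequence of strict monotonicity. Suppose that, in a ball, $\phi^j\to\phi$ uniformly and $|D\phi^j|\le c_*+o(1)$. Suppose also that $A^j-A(D\phi^j)\to0$ and $\operatorname{div}A^j\to0$ in $L^\infty$. Testing with $\chi(\phi^j-\phi)$, for a cutoff $\chi$, gives
$$\int\chi\,\big(A^j-A(D\phi)\big)\cdot D(\phi^j-\phi)\to0 .$$
By Lemma 3.1, $D\phi^j\to D\phi$ locally in measure. In particular, $\mathcal S(C_0)$ is closed under locally uniform convergence.

**Lemma 5.1.** *Let $\phi$ be a locally uniform limit of $r^{-1}(\varphi(T+rx)-\varphi(T))$ along a sequence $r\to0$. Then $(\phi,\eta)\in\mathcal S(C_0)$ for some $\eta$ and $C_0$. Moreover, $\{b>0\}$ is connected and has the origin on its boundary.*

*Proof.* For $e=z_1/|z_1|$, we have $e\cdot z_0>e\cdot z_1>c_*$. Hence there are $\delta>0$ and an open convex cone $\mathcal C$ about $e$ such that
$$e'\cdot D(\bar\varphi-\varphi)\ge\delta|e'|\qquad\text{a.e. in }\Omega\text{ near }T,\text{ for all }e'\in\mathcal C.$$
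Integrating, we obtain
$$(\bar\varphi-\varphi)(\xi+e')\ge(\bar\varphi-\varphi)(\xi)+\delta|e'|\tag{5.4}$$
for $\xi\in\overline\Omega$ near $T$ and small $e'\in\mathcal C$. The limit $b$ satisfies the same inequality, for all $e'\in\mathcal C$, at the origin and at each point of $\{b>0\}$. Since $b(0)=0$ and any two translates of $\mathcal C$ intersect, the last assertion follows.

Along a subsequence, the rescaled mass fluxes converge weakly-$*$ to a bounded divergence-free field $A^\infty$. By the compactness statement above, $A^\infty=A(D\phi)$ in $\{b>0\}$. Choose a Lipschitz function $\eta$ with
$$D\eta=\big(A^\infty+\kappa(D\phi)^\perp-F_*\big)^\perp .$$
Then (5.3) holds.

If $b(x)=0$, then (5.4) shows that each compact subset of $x-\mathcal C$ is undisturbed for all small $r$ in the sequence. By (5.1), $\eta$ is constant on $x-\mathcal C$. Any two of these cones intersect, so we may normalize $\eta$ to vanish on $\{b=0\}$. Finally, (5.4) gives $b\ge\delta\operatorname{dist}(\cdot,\{b=0\})$, and (5.2) follows. ∎

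### 5.2. A Liouville theorem

**Proposition 5.1.** *If $(\phi,\eta)\in\mathcal S(C_0)$, then $\eta\equiv0$.*

*Proof.* We regard $(b_0,b_1,\eta)$ as a surface whose boundary lies on two coordinate axes, and compare it with the cones $\eta^2=t^2b_0b_1$. The proof has four steps.

**1. An interior contact point.** Suppose that
$$t:=\sup_{\{b>0\}}\frac{|\eta|}{\sqrt{b_0b_1}}\in(0,C_0].$$
Along a maximizing sequence $x^j$, (5.2) implies that $\max(b_0,b_1)\le Cb$. Since $b_0-b_1=-u_1x_1$, the distance from $x^j$ to the line $\{x_1=0\}$ is at most $Cb(x^j)$.

The class $\mathcal S(C_0)$ is invariant under dilations and, after adding a constant to $\phi$, under translations along this line. We may thus arrange that $b(x^j)=1$ and that $x^j$ is bounded. Passing to a limit, we obtain a pair in $\mathcal S(C_0)$, still denoted by $(\phi,\eta)$, with $|\eta|\le t\sqrt{b_0b_1}$ everywhere and equality at a point $\hat x\in\{b>0\}$.

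Choose the sign so that $\pm\eta(\hat x)>0$. Let $\lambda=\sqrt{b_1(\hat x)/b_0(\hat x)}$, and set
$$L=\tfrac t2\big(\lambda b_0+\lambda^{-1}b_1\big)\mp\eta,\qquad\sigma=\lambda b_0-\lambda^{-1}b_1 .$$
Then $L\ge\frac t2\big(\sqrt{\lambda b_0}-\sqrt{b_1/\lambda}\big)^2$. Therefore, for some $\delta>0$,
$$L(\hat x)=0,\qquad L\ge\delta\sigma^2\quad\text{near }\hat x.\tag{5.5}$$

**2. The state at the contact point.** Near $\hat x$, we have $DL=G(D\phi)$, where
$$G(z)=\tfrac t2\big(\lambda(z_0-z)+\lambda^{-1}(z_1-z)\big)\mp(F(z)-F_*)^\perp=g_0+\alpha z\mp A(z)^\perp$$
for constants $g_0\in\mathbb R^2$ and $\alpha\in\mathbb R$. The image of $\{|z|\le c_*\}$ under $G$ is a closed disc. It contains the origin, since otherwise $L$ would be strictly monotone in some direction and could not have a local minimum. Let $G(\hat z)=0$ with $|\hat z|\le c_*$, and put
$$p=D\phi-\hat z,\qquad Q=A(D\phi)-A(\hat z),\qquad M=p\cdot Q .$$
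The fields $p^\perp$ and $Q$ are divergence-free near $\hat x$. By Lemma 3.1,
$$DL=\alpha p\mp Q^\perp,\qquad |p|^3+|Q|^2\le CM.\tag{5.6}$$
Also, $D\sigma=\mathbf k+O(|p|)$, where $\mathbf k=\lambda(z_0-\hat z)-\lambda^{-1}(z_1-\hat z)$.

We check that $\mathbf k\ne0$. Otherwise, $\hat z$ lies on the line through $z_0$ and $z_1$, so $\hat z=(-\hat w,-\tau)$. The second component of $G(\hat z)=0$ then says that $F(\hat z)$ and $F_*$ have equal first components; that is, $\rho(\hat z)\hat w=\rho_1w_1$. For fixed $\tau$, the function $w\mapsto\rho w$ first increases and then decreases on $\{w>0\}$. It therefore takes the value $\rho_1w_1$ only at $w_0$ and $w_1$. This contradicts $|\hat z|\le c_*$.

**3. Energy estimates on sublevel sets.** For small $\varepsilon>0$, let
$$\zeta=\big(\varepsilon-L-|x-\hat x|^6\big)_+,\qquad E=\{\zeta>0\}.$$
Write $\langle\cdot\rangle$ for the average over $E$. On $E$, we have $|D\zeta+DL|\le h:=6\varepsilon^{5/6}$.

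If $\alpha\ne0$, use $\int Q\cdot D\zeta=0$ and $Q\cdot DL=\alpha M$. This gives
$$\langle M\rangle\le Ch\langle|Q|\rangle\le Ch\langle M\rangle^{1/2}.$$
Hence $\langle M\rangle\le Ch^2$, and $\langle|DL|\rangle\le C\langle|p|\rangle\le Ch^{2/3}$.

If $\alpha=0$, use $\int p^\perp\cdot D\zeta=0$ and $p^\perp\cdot DL=\mp M$. This gives
$$\langle M\rangle\le h\langle|p|\rangle\le Ch\langle M\rangle^{1/3}.$$
Hence $\langle M\rangle\le Ch^{3/2}$, and $\langle|DL|\rangle=\langle|Q|\rangle\le Ch^{3/4}$.

In both cases,
$$\langle|p|\rangle=o(1),\qquad\langle|D\zeta|\rangle\le C\varepsilon^{5/9}\qquad\text{as }\varepsilon\to0.\tag{5.7}$$

**4. The contradiction.** By (5.5), $|\sigma|\le C\varepsilon^{1/2}$ on $E$. Integrating by parts and using (5.7), we obtain
$$|\mathbf k|^2\int\zeta\le\int\zeta\,\mathbf k\cdot D\sigma+C\varepsilon\int_E|p|=-\int\sigma\,\mathbf k\cdot D\zeta+o(\varepsilon)|E|=o(\varepsilon)|E|,$$
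since $\frac12+\frac59>1$.

The function $g(\varepsilon)=\int\zeta$ is locally Lipschitz, and $g'=|E|$ a.e. Thus $\varepsilon g'\ge4g$ for a.e. small $\varepsilon$, which implies $g(\varepsilon)\le C\varepsilon^4$. On the other hand, $L$ is Lipschitz and vanishes at $\hat x$, so $g(\varepsilon)\ge\varepsilon^3/C$. This contradiction proves the proposition. ∎

### 5.3. Completion of the proof

Let $\phi$ be a blow-up limit as in Lemma 5.1. By Proposition 5.1, $F(D\phi)=F_*$ a.e. in $\{b>0\}$. Therefore $D\phi$ equals the unique vector $z_2$ with $|z_2|\le c_*$ and $F(z_2)=F_*$. For $i=0,1$,
$$A(z_2)-A(z_i)=-\kappa(z_2-z_i)^\perp,$$
so that $H_i(z_2)=0$.

By Lemma 5.1, $\phi=z_2\cdot x$ in $\{b>0\}$. This set is then open and closed in the convex sector $\{z_2\cdot x<\min(z_0\cdot x,z_1\cdot x)\}$, and hence coincides with it. Thus every blow-up limit equals $\min_{i=0,1,2}z_i\cdot x$, which proves (ii).

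For (iii), regard $f=|F|^2=m^2+\kappa^2q^2$ as a function of $q^2$. With the Mach number $\mathcal M=q/c$,
$$f'=\kappa^2+\rho^2(1-\mathcal M^2),\qquad f''=\frac{\rho^2}{2c^2}\big((3-\gamma)\mathcal M^2-4\big).$$
Since $\mathcal M$ increases with $q$, the function $f'$ is either strictly decreasing, or strictly decreasing and then strictly increasing. Now $f$ takes the same value at $|z_2|^2<|z_1|^2<|z_0|^2$. By Rolle's theorem, $f'$ has a zero on each side of $|z_1|^2$, and so $f'(|z_1|^2)<0$. This means that $|z_1|^2>c_1^2(1+\tan^2\theta_T)$, or equivalently,
$$w_0^2\sin^2\theta_T+w_1^2\cos^2\theta_T>c_1^2 .$$
By (2.5), $\theta_T>\theta^{\rm t}$. The proof of Theorem 2.1 is complete. ∎

## 6. Application to Shock Reflection by a Wedge

To apply Theorem 2.1, we show that a solution without supersonic patches is compressive, that it has a triple point when $\theta_{\rm w}<\theta^{\rm d}$, and that this point cannot lie too high on $S_0$.

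We use the auxiliary function $\Pi(\xi)=\xi_2+|\xi|^2$. It satisfies $D^2\Pi=2I$, and $D\Pi\cdot\nu>0$ on $\partial\Lambda$.

### 6.1. The disturbance is compressive

**Lemma 6.1.** *If $\varphi$ is subsonic in $\{\varphi>\bar\varphi\}$, then $\varphi\le\bar\varphi$ in $\Lambda$.*

*Proof.* Suppose that the bounded set $\{\varphi>\varphi_i\}$ is nonempty. For small $\delta>0$, the function $\varphi-\varphi_i+\delta\Pi$ has a local maximum at a point of this set. Since $\mathbf v_i\cdot\nu\le0$ on $\partial\Lambda$, the function $\psi=\varphi_i-\delta\Pi+{\rm const}$ touches $\varphi$ from above there. But $D^2\psi+I=-2\delta I$, so (2.2) contradicts Lemma 3.2. ∎

### 6.2. Below the detachment angle, the reflection point is disturbed

**Lemma 6.2.** *Assume that $\varphi\le\bar\varphi$, that $\varphi$ is subsonic in $\Omega$, and that $\theta_{\rm w}<\theta^{\rm d}$. Then $P_0\in\Omega$.*

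*Proof.* **1.** We first show that $\tilde H_1(q\mathbf t)>0$ at $P_0$ for every real $q$. This function is given by (2.4), with $m$ replaced by the odd extension of $\tilde m$.

It is positive for $q\le0$. It is positive for $q\ge U$, since $\tilde m(q)\ge m(U)>\rho_1U$ there. It has no zero in $[0,\min(U,c_*)]$, because there is no state (2). Finally, if $c_*<U$, it is affine on $[c_*,U]$ and positive at both endpoints.

**2.** Suppose that $\varphi(P_0)=\bar\varphi(P_0)$. Write $\xi=P_0+x\mathbf t+y\nu_{\rm w}$. The quadrant $\{x>0,\ y\ge0\}$ lies in $\{\xi_1<w_0\}$, and
$$\varphi-\varphi(P_0)\le Ux-Vy$$
by the concavity of $\varphi_1$. Let $\ell$ be a Lipschitz constant of $\varphi$ near $P_0$, and fix $N$ with $U-VN<-\ell-2$. For $0<\varepsilon\le(N+N^2)^{-1}$, put
$$q=\limsup_{\substack{x\to0+\\ 0\le y\le Nx}}\frac{\varphi-\varphi(P_0)+\varepsilon y+\varepsilon y^2/x}{x}\in[-\ell,\,U+1].$$
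Rescale along a sequence that realizes this upper limit, using the values $x=r_j$ as the scales. A limit of the rescaled functions lies below
$$\psi=qx-\varepsilon y-\varepsilon y^2/x$$
in the sector, with equality at a point $(1,y_*)$. By the choice of $N$, we have $0\le y_*<N$. At this point,
$$D\psi=z_*:=\big(q+\varepsilon y_*^2,\ -\varepsilon(1+2y_*)\big),\qquad D^2\psi=-2\varepsilon\,\mathbf k\otimes\mathbf k,\qquad\mathbf k=(-y_*,1).$$

Add a quartic term to $\psi$ to make the contact strict, and undo the scaling. We obtain functions $\psi_j$ that touch $\varphi$ from above at points $\xi^j\to P_0$, with
$$D\psi_j(\xi^j)\to z_*,\qquad r_jD^2\psi_j(\xi^j)\to-2\varepsilon\,\mathbf k\otimes\mathbf k .$$
The condition at the wall is satisfied because $z_*\cdot\nu_{\rm w}<0$.

**3.** For small $\varepsilon$, Step 1 gives $\tilde H_1(z_*)>0$. By Lemma 3.3, $\xi^j\in\Omega$ for large $j$. Lemma 3.2 then yields
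$$|z_*|\le c_*\le c,\qquad c^2|\mathbf k|^2\le(z_*\cdot\mathbf k)^2 .$$
However, $|z_*\cdot\mathbf k|\le cy_*+\varepsilon(1+2N)$, while $|\mathbf k|^2=1+y_*^2$. This is a contradiction for small $\varepsilon$. ∎

### 6.3. Comparison with uniform states

**Lemma 6.3.** *Let $P\in S_0$. Let $\varphi_a$ be a uniform state, with velocity $\mathbf v_a$ and density $\rho_a>\rho_1$, such that $\varphi_a(P)=\bar\varphi(P)$ and*
$$\mathbf v_a\cdot(0,1)>0,\qquad\mathbf v_a\cdot\nu_{\rm w}\ge0,\qquad(\mathbf v_a-\mathbf v_1)\cdot P\ge0,\tag{6.1}$$
$$H_0(D\varphi_a)\le0,\qquad H_1(D\varphi_a)\le0\qquad\text{at }P.\tag{6.2}$$
*Assume that $\varphi\le\bar\varphi$, and that $\varphi$ is subsonic in $\{\varphi<\min(\bar\varphi,\varphi_a)\}$. Then $\varphi\ge\varphi_a$ on $\overline\Omega$. In particular, no point of $S_0$ above $P$ belongs to $\overline\Omega$.*

*Proof.* **1.** Suppose that $t=\max_{\overline\Omega}(\varphi_a-\varphi)>0$. For small $\delta>0$, choose $t_\delta$ so that
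$$\psi=\varphi_a+\delta\Pi-t_\delta\le\varphi\qquad\text{on }\overline\Omega,$$
with equality at a point $\xi^\delta$. Then $t_\delta\to t$ as $\delta\to0$, and $D\psi\cdot\nu>0$ on $\partial\Lambda$ by (6.1). Since $D^2\psi+I=2\delta I$, Lemma 3.2 shows that $\xi^\delta\notin\Omega$. Hence $\varphi=\bar\varphi$ at $\xi^\delta$.

By (6.1), the affine function $\varphi_a-\varphi_1=(\mathbf v_a-\mathbf v_1)\cdot(\xi-P)$ is nonpositive at $O$ and at $P_0$. Therefore $\xi^\delta\notin\overline{OP_0}$, and Lemma 3.4 applies. Letting $\delta\to0$, we find $i\in\{0,1\}$ and a point $\xi^*$ at which
$$\varphi_a-\varphi_i=t,\qquad\tilde H_i(D\varphi_a)\ge0.\tag{6.3}$$

**2.** Write $\mathbf v_a-\mathbf v_i=\sigma n$ with $\sigma>0$ and $|n|=1$, and let $W_0=n\cdot(P-\mathbf v_i)$. Condition (6.2) reads
$$\rho_a(W_0-\sigma)\ge\rho_iW_0 .$$
Since $\rho_a>\rho_i$, this implies $W_0>\sigma$.

At $\xi^*$, we have $W:=n\cdot(\xi^*-\mathbf v_i)=W_0+t/\sigma$ and $\tilde\rho(D\varphi_a,\varphi_a-t)\ge\rho_a$. Hence
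$$\tilde H_i(D\varphi_a)=\sigma\big(\rho_iW-\tilde\rho\,(W-\sigma)\big)\le\sigma\big(\rho_iW-\rho_a(W-\sigma)\big)\le-(\rho_a-\rho_i)t<0 .$$
This contradicts (6.3).

The last assertion follows because $\varphi_a>\bar\varphi$ on $S_0$ above $P$. ∎

**Lemma 6.4.** *A state (2) for an angle $\theta\ge\theta_{\rm w}$ satisfies the hypotheses on $\varphi_a$ in Lemma 6.3, with $P=P(\theta)$.*

*Proof.* We have $q_2<U<q_0$. Thus $\rho_2>\rho_1$ and $\mathbf v_2=(q_0-q_2)(\cos\theta,\sin\theta)$. Also, $(\mathbf v_2-\mathbf v_1)\cdot P=q_0(U-q_2)>0$. This proves (6.1).

Both $q_2$ and $q_0$ are zeros of (2.4), the latter by the Rankine–Hugoniot conditions on $S_0$. It follows that $m(q_2)>\rho_1U>m(q_0)$, and so
$$H_0(q_2\mathbf t)=\big(m(q_2)-m(q_0)\big)(q_2-q_0)<0 .$$
Since $H_1(q_2\mathbf t)=0$, (6.2) holds. ∎

### 6.4. Proofs of Theorems 2.2 and 2.3

*Proof of Theorem 2.2.* **1.** Let $\theta_{\rm w}<\theta^{\rm d}$, and suppose that $\varphi$ is subsonic in $\Omega$. By Lemmas 6.1 and 6.2, $\varphi\le\bar\varphi$ and $P_0\in\Omega$. The highest point $T=P(\theta_T)$ of the compact set $\overline\Omega\cap S_0$ is therefore a compressive triple point. Theorem 2.1 gives $\theta_T>\theta^{\rm t}$.

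On the other hand, Lemmas 6.3 and 6.4, with $\theta=\theta^{\rm d}$, give $\theta_T\le\theta^{\rm d}$. These two inequalities are incompatible with (2.6), which proves the first assertion.

**2.** If (2.6) fails, take $P=P(\theta^{\rm t})=(w_0,\tau)$. At this point, $\mathcal M_1:=|z_1|/c_1=1/\cos\theta^{\rm t}>1$. For small $\varepsilon>0$, let $\varphi_a$ be the uniform state with $\varphi_a(P)=\bar\varphi(P)$ and $D\varphi_a(P)=(1-\varepsilon)z_1$. Then
$$\rho_a>\rho_1,\qquad\mathbf v_a=\mathbf v_1+\varepsilon(P-\mathbf v_1).$$
At $P$, we have $H_1(D\varphi_a)<0$ by (2.3), and
$$H_0(D\varphi_a)=-\varepsilon\big((\rho_1-\rho_0)\tau^2+\rho_1(\mathcal M_1^2-1)w_1u_1\big)+O(\varepsilon^2)<0 .$$
Fix such an $\varepsilon$. Condition (6.1) holds whenever $\theta_{\rm w}$ does not exceed the polar angle of $\mathbf v_a$, which lies in $(0,\theta^{\rm t})$. For these wedge angles, Lemma 6.3 gives $\theta_T\le\theta^{\rm t}$, and we again reach a contradiction. ∎

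*Proof of Theorem 2.3.* Lemma 6.1 gives $\varphi\le\bar\varphi$. Lemmas 6.3 and 6.4, with $\theta=\theta_{\rm w}$, give $\varphi\ge\min(\bar\varphi,\varphi_2)$ and show that $\overline\Omega$ contains no point of $S_0\setminus\{P_0\}$. Finally, $\varphi_2-\varphi_0=\mathbf v_2\cdot(\xi-P_0)\ge0$ in $\Lambda\cap\{\xi_1\ge w_0\}$, so $\varphi=\varphi_0$ there. ∎
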